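\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath}

\def\ffi{\varphi}
\def\eps{\varepsilon}
\def\R{{\mathbb{R}}}
\def\C{{\mathbb{C}}}
\def\Z{{\mathbb{Z}}}
\def\dd{\,\mathrm{d}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{coro}[lemma]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Rearrangements and Nazarov's uncertainty principle]{Dimension-free bounds for Fourier transforms of rearrangements and Nazarov's uncertainty principle in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Jaming bounded the $L^2$ mass of a Fourier transform on a set $\Sigma\subset\R^d$ by the mass, on the ball of the same measure, of the Fourier transform of the symmetric decreasing rearrangement. We lower the constant from at least exponential in $d$ to $O(d/\log d)$. It becomes independent of $d$ when the ball is dilated by any fixed factor larger than $1$.

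We then study the reverse inequality that he conjectured, and prove Nazarov's uncertainty principle with the constant $8e^{C\sqrt{|S||\Sigma|}}$ for all sets of finite measure in every dimension $d\geq2$. This exponent is optimal in the plane and settles the Nazarov-type conjecture there. For $d\geq3$ we reach the conjectured exponent up to a logarithmic factor when one of the sets is bounded.
\end{abstract}

\maketitle

\section{Introduction}

Symmetric decreasing rearrangement tends to move the energy of a function towards low frequencies. Following work of Montgomery \cite{Mo} on Fourier series and of Donoho and Stark \cite{DS} on band-limited signals, Jaming \cite{Ja2} made this precise: for every $\Sigma\subset\R^d$ of finite positive measure and every $\ffi\in L^2(\R^d)$,
\begin{equation}\label{eq:jaming}
\int_\Sigma|\widehat\ffi(\xi)|^2\dd\xi\leq\kappa_d\int_{\Sigma^*}\bigl|\widehat{|\ffi|^*}(\xi)\bigr|^2\dd\xi .
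\end{equation}
Here $\Sigma^*$ is the centered ball of measure $|\Sigma|$. The constant given by his proof grows at least exponentially with $d$, and we know of no later improvement. The recent solution of the Donoho--Stark conjecture by Abreu and Speckbacher \cite{AS} is related, but it compares suprema over all band-limited functions on the line and does not give \eqref{eq:jaming}. Our first result is the following.

\begin{theorem}\label{th:L2}
There is an absolute constant $C$ such that, for every $d\geq1$, every $0\leq\eps\leq1$, every $\Sigma\subset\R^d$ of finite positive measure and every $\ffi\in L^2(\R^d)$,
$$
\int_\Sigma|\widehat\ffi(\xi)|^2\dd\xi\leq\frac{Cd}{\log(2d)+\eps d}\int_{(1+\eps)\Sigma^*}\bigl|\widehat{|\ffi|^*}(\xi)\bigr|^2\dd\xi .
$$
\end{theorem}

Thus \eqref{eq:jaming} holds with $\kappa_d=Cd/\log(2d)$, and for $\eps>0$ the constant is at most $C/\eps$ in all dimensions.

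Whatever its constant, \eqref{eq:jaming} says nothing once $\widehat{|\ffi|^*}$ has most of its mass in $\Sigma^*$. To cover this regime, Conjecture~1 of \cite{Ja2} proposes the reverse inequality on the complements,
\begin{equation}\label{eq:reverse}
\int_{\R^d\setminus\Sigma^*}\bigl|\widehat{|\ffi|^*}(\xi)\bigr|^2\dd\xi\leq\kappa\int_{\R^d\setminus\Sigma}|\widehat\ffi(\xi)|^2\dd\xi ,
\end{equation}
with $\kappa$ depending only on $d$. We will see that this fails for every $\Sigma$. Jaming also proposed a restricted form, in which $\ffi$ vanishes outside a set $S$ of finite measure and $\kappa=C_de^{C_d(|S||\Sigma|)^{1/d}}$.

The restricted form is tied to the uncertainty principle. Let $D(S,\Sigma)$ be the best constant in
$$
\|\ffi\|_2^2\leq D(S,\Sigma)\left(\int_{\R^d\setminus S}|\ffi(x)|^2\dd x+\int_{\R^d\setminus\Sigma}|\widehat\ffi(\xi)|^2\dd\xi\right),\qquad\ffi\in L^2(\R^d).
$$
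It is finite for sets of finite measure \cite{AB,Be}. Nazarov \cite{Na} proved that $D(S,\Sigma)\leq Ce^{C|S||\Sigma|}$ for $d=1$, and Conjecture~2 of \cite{Ja2} is that in general
\begin{equation}\label{eq:conj}
D(S,\Sigma)\leq C_d\,e^{C_d(|S||\Sigma|)^{1/d}}.
\end{equation}
For $d\geq2$, Jaming \cite{Ja1} obtained the exponent
$$
C_d\min\bigl(|S||\Sigma|,\ |S|^{1/d}w(\Sigma),\ w(S)|\Sigma|^{1/d}\bigr),
$$
where $w$ is the mean width. For arbitrary sets this is $C_d|S||\Sigma|$. To our knowledge it has remained the best bound; see for instance the introduction of \cite{GY}. We replace it by its square root.

\begin{theorem}\label{th:naz}
There is an absolute constant $C$ such that, for every $d\geq2$ and all sets $S,\Sigma\subset\R^d$ of finite measure,
$$
D(S,\Sigma)\leq8\,e^{C\sqrt{|S||\Sigma|}}.
$$
Moreover, \eqref{eq:reverse} holds with $\kappa=8e^{C\sqrt{|S||\Sigma|}}$ for every $\ffi\in L^2(\R^d)$ vanishing outside $S$. In particular, \eqref{eq:conj} and the restricted form of \eqref{eq:reverse} are true for $d=2$.
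\end{theorem}

In the plane, the function $e^{-\pi|x|^2}$ and two equal centered discs give $D(S,\Sigma)\geq\frac12e^{2\sqrt{|S||\Sigma|}}$. The bound on $D$ is therefore optimal there, up to the value of $C$. For $d\geq3$ we do not prove \eqref{eq:conj} for all sets, but we come within a logarithm of it when one set is bounded.

\begin{theorem}\label{th:log}
Let $S,\Sigma\subset\R^d$ have finite positive measure, and assume that one of them lies in a parallelepiped whose volume is $K$ times its measure. Then
$$
D(S,\Sigma)\leq C_d\exp\Bigl(C_d(|S||\Sigma|)^{1/d}(1+\log K)^{\gamma_d}\Bigr),\qquad\gamma_d=\frac{(d-1)(d-2)}{2d}.
$$
\end{theorem}

Under the same hypothesis, the mean width bound gives $K^{1/d}$ in place of the logarithm.

\medskip

Section 2 collects notation and the classical facts we use. Theorem \ref{th:L2} is proved in Section 3. Section 4, which is independent of Section 3, contains the proofs of Theorems \ref{th:naz} and \ref{th:log} and the counterexample to Conjecture~1. We end with an application to the Schr\"odinger equation and with the questions left open.

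\section{Preliminaries and notation}

\subsection{Generalities}
All sets are Borel sets, and $\widehat\ffi(\xi)=\int\ffi(x)e^{-2i\pi\langle x,\xi\rangle}\dd x$. The letters $c,C$ denote positive absolute constants, while $C_d$ may depend on $d$. We put
$$
\nu=\frac d2,\qquad\mu=\frac d4,\qquad\ell=\log(\pi d),\qquad\omega=|B(0,1)|=\frac{\pi^\nu}{\Gamma(\nu+1)}.
$$
The Babenko--Beckner inequality \cite{Bk} states that, for $1<p\leq2$ and $1/p+1/q=1$,
\begin{equation}\label{eq:beckner}
\|\widehat\ffi\|_q\leq\bigl(p^{1/p}q^{-1/q}\bigr)^{\nu}\|\ffi\|_p .
\end{equation}
We use Nazarov's theorem \cite{Na} in the following form. There is a constant $A\geq1$ such that, for $E,F\subset\R$,
\begin{equation}\label{eq:nazarov}
2D(E,F)\leq e^{At}\qquad\text{whenever }|E||F|\leq t\text{ and }t\geq\tfrac1{10}.
\end{equation}
Replacing $\ffi$ by $\overline{\widehat\ffi}$ shows that $D$ is symmetric. Also $D(MS,{}^tM^{-1}\Sigma+b)=D(S,\Sigma)$ for every invertible matrix $M$ and every $b\in\R^d$.

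\subsection{Bessel functions}
For $0<z\leq1$, let $s=s(z)=\sqrt{1-z^2}$ and let $\Omega$ be Kapteyn's function
$$
\Omega(z)=\frac{ze^s}{1+s}=e^s\sqrt{\frac{1-s}{1+s}},\qquad\text{so that}\qquad\frac{z\,\Omega'(z)}{\Omega(z)}=s(z).
$$
By Bessel's equation,
\begin{equation}\label{eq:energy}
\Lambda(x):=x^2J_\mu'(x)^2+(x^2-\mu^2)J_\mu(x)^2=2\int_0^xJ_\mu(u)^2u\dd u ,
\end{equation}
so $\Lambda$ is increasing.

\begin{lemma}\label{lem:bessel}
For every $d\geq1$, $0<z\leq1$ and $0\leq\delta\leq1/4$,
$$
\mathrm{(i)}\quad J_\mu(\mu z)^2\geq\frac{c\,\Omega(z)^{\nu}}{\nu s(z)+\nu^{2/3}},\qquad\qquad\mathrm{(ii)}\quad\Lambda(\mu e^\delta)\geq c\mu\sqrt{\delta+\nu^{-2/3}}.
$$
\end{lemma}

\begin{proof}
(i) Define $\zeta\geq0$ by $\frac23\zeta^{3/2}=-\log\Omega(z)=\operatorname{artanh}s-s$, so that $\zeta\geq cs^2$. Olver's uniform expansion \cite[Chapter 11, \S10]{Ol} gives
$$
J_\mu(\mu z)=(1+o(1))\,(4\zeta/s^2)^{1/4}\mu^{-1/3}\operatorname{Ai}(\mu^{2/3}\zeta)
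$$
as $\mu\to\infty$, uniformly in $0<z\leq1$. Since $\operatorname{Ai}(u)\geq c(1+u)^{-1/4}e^{-\frac23u^{3/2}}$ for $u\geq0$, we get (i) for large $d$. For the finitely many other $d$, note that $\Omega(z)\leq ez$ and that $z^{-\mu}J_\mu(\mu z)$ is positive and continuous on $[0,1]$.

(ii) If $1-\frac12\min(1,\mu^{-2/3})\leq z\leq1$, then $-\log\Omega(z)\leq Cs^3\leq C/\mu$, and (i) gives $J_\mu(\mu z)^2\geq c\mu^{-2/3}$. Hence $\Lambda(\mu)\geq c\mu^{2/3}$ by \eqref{eq:energy}. This proves (ii) when $\delta\leq C_0\mu^{-2/3}$, for any fixed $C_0$.

Assume now that $\delta>C_0\mu^{-2/3}$ with $C_0$ large; in particular $\mu\geq1/2$. Write $J_\mu=M\cos\vartheta$, where $M$ and $\vartheta$ are the modulus and phase of the Hankel function. The Wronskian identity reads $M^2\vartheta'=2/(\pi x)$, and $M(x)^2\leq\frac2\pi(x^2-\mu^2)^{-1/2}$ for $x>\mu$ \cite[\S13.74]{Wa}. Thus $\vartheta'\geq c\sqrt\delta$ on $[\mu e^{\delta/2},\mu e^\delta]$, and $\vartheta$ increases on this interval by at least $c\mu\delta^{3/2}\geq\pi$. So the interval contains a zero $x_0$ of $J_\mu$, and
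$$
\Lambda(\mu e^\delta)\geq\Lambda(x_0)=\tfrac2\pi x_0\vartheta'(x_0)\geq c\mu\sqrt\delta .\qedhere
$$
\end{proof}

\subsection{Rearrangements}\label{sec:rear}
The map $\ffi\mapsto|\ffi|^*$ commutes with dilations, preserves $L^p$ norms and is a contraction on $L^2$ \cite[Chapter 3]{LL}. It is therefore enough to prove Theorem \ref{th:L2} for simple functions in $L^2$.

Let $\ffi$ be such a function, and let $t_1<\dots<t_n$ be the positive values taken by $|\ffi|$ on sets of positive measure. With $t_0=0$, put
$$
c_k=t_k-t_{k-1},\qquad E_k=\{|\ffi|\geq t_k\},\qquad\ffi_k=\chi_{E_k}\,\ffi/|\ffi|,
$$
and define $r_k$ by $|E_k|=\omega r_k^d$. Then
$$
\ffi=\sum_kc_k\ffi_k,\qquad f:=|\ffi|^*=\sum_kc_k\chi_{B(0,r_k)}.
$$
We further set
$$
m_k=c_kr_k^\nu,\qquad H(t)=\sum_km_kJ_\nu(r_kt),\qquad N(a)=\left(\int_0^aH(t)^2\,\frac{\mathrm{d}t}t\right)^{1/2}.
$$
Since $\widehat f(\xi)=|\xi|^{-\nu}H(2\pi|\xi|)$, we have
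\begin{equation}\label{eq:N}
\int_{B(0,a/2\pi)}|\widehat f(\xi)|^2\dd\xi=d\omega\,N(a)^2 .
\end{equation}

\section{The $L^2$ theorem}

As in \cite{Mo,Ja2}, we split $\ffi$ according to the size of its level sets. The cut is made here at the radius $\nu$, near which $J_\nu$ starts to oscillate. We keep the notation of Section \ref{sec:rear}.

\subsection{Two lower bounds for $N$}
To prevent cancellation between the terms of $H$, we test it against kernels that are squares. This is a classical device for Bessel integrals; see \cite{Ga}.

\begin{lemma}\label{lem:small}
We have $\displaystyle\sum_{r_k\leq\nu}m_kJ_\mu(r_k/2)^2\leq C\sqrt\ell\,N(1)$.
\end{lemma}

\begin{proof}
Neumann's formula \cite[\S5.43]{Wa} gives
$$
J_\mu(\lambda r/2)^2=\frac2\pi\int_0^\lambda\frac{J_\nu(rt)}{\sqrt{\lambda^2-t^2}}\dd t .
$$
Let $\eta=1/(2d)$, and let $G(r)\geq0$ be the average of the left-hand side over $\lambda\in[1-\eta,1]$. Then $G(r)=\int_0^1J_\nu(rt)g(t)\dd t$, where
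$$
0\leq g(t)=\frac2{\pi\eta}\int_{\max(t,1-\eta)}^1\frac{\mathrm{d}\lambda}{\sqrt{\lambda^2-t^2}}\leq\frac C{\sqrt{1-t+\eta}}.
$$
By Cauchy--Schwarz,
$$
\sum_km_kG(r_k)=\int_0^1H(t)g(t)\dd t\leq N(1)\left(\int_0^1g(t)^2t\dd t\right)^{1/2}\leq C\sqrt\ell\,N(1).
$$
Finally, $x^{-\mu}J_\mu(x)$ is positive and decreasing on $(0,\mu]$. For $r\leq\nu$ this gives $G(r)\geq(1-\eta)^{\nu}J_\mu(r/2)^2\geq\frac12J_\mu(r/2)^2$.
\end{proof}

\begin{lemma}\label{lem:large}
For $0\leq\delta\leq1/4$,
$$
\Bigl\|\sum_{r_k>\nu}c_k\ffi_k\Bigr\|_2^2\leq\frac C{\delta+\nu^{-2/3}}\,d\omega\,N(e^\delta)^2 .
$$
\end{lemma}

\begin{proof}
In this proof $\|\cdot\|$ is the norm of $L^2((0,\infty),\mathrm{d}x/x)$. Put $a=e^\delta$, $y=\mu a$ and
$$
h(x)=\int_0^1J_\mu(yxt)J_\mu(yt)\,t\dd t,\qquad h_1=h(1)=\frac{\Lambda(y)}{2y^2}.
$$
By Lemma \ref{lem:bessel},
\begin{equation}\label{eq:h1}
(\mu h_1)^2\geq c(\delta+\nu^{-2/3}).
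\end{equation}

\emph{Step 1: two properties of $h$.} The recurrence relations for Bessel functions give
$$
xh'(x)\pm\mu h(x)=\pm yx\int_0^1J_{\mu\mp1}(yxt)J_\mu(yt)\,t^2\dd t .
$$
We apply Plancherel's theorem for the Hankel transforms of orders $\mu\mp1>-1$ and average the two identities. This yields
$$
\|xh'\|^2+\mu^2\|h\|^2=\int_0^1J_\mu(yt)^2t^3\dd t\leq h_1 .
$$
Consequently
\begin{equation}\label{eq:hL1}
\int_0^\infty\bigl|\nu h^2+x(h^2)'\bigr|\,\frac{\mathrm{d}x}x\leq\nu\|h\|^2+2\|h\|\,\|xh'\|\leq\frac{4h_1}\mu .
\end{equation}
Next, \eqref{eq:energy} shows that $u^2J_\mu'(u)^2\leq\Lambda(y)+\mu^2J_\mu(u)^2$ for $0<u\leq y$. For $\frac12\leq x\leq1$, Cauchy--Schwarz then gives
$$
|xh'(x)|^2\leq h_1\left(\frac{\Lambda(y)}2+\frac{\mu^2\Lambda(yx)}{2y^2x^2}\right)\leq5y^2h_1^2 .
$$
Let $\beta=1/(6y)$. As $y\geq1/4$, we have $e^{-\beta}\geq1/2$, and therefore
\begin{equation}\label{eq:hump}
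h(x)\geq h_1/2\qquad\text{for }e^{-\beta}\leq x\leq1 .
\end{equation}

\emph{Step 2: a band-limited test function.} Let
$$
W=\sum_{r_k>\nu}m_k\chi_{[r_k,r_ke^\beta]},\qquad G(r)=\int_\nu^\infty h(r/\rho)^2\,W(\rho)\,\frac{\mathrm{d}\rho}\rho\geq0 .
$$
The function $w^{-\mu}J_\mu(w)$ is even, entire and $O(e^{|\operatorname{Im}w|})$, and $2y/\rho\leq a$ for $\rho\geq\nu$. Hence $G(r)=r^\nu\Phi(r)$, where $\Phi$ is even, entire and $O(e^{a|\operatorname{Im}w|})$. Define on $\R^d$
$$
\psi(x)=\operatorname{div}\bigl(x\,\Phi(|x|)\bigr)=d\,\Phi(|x|)+|x|\Phi'(|x|).
$$
In polar coordinates, \eqref{eq:hL1} and Young's inequality give
$$
\|\psi\|_2=\sqrt{d\omega}\,\|\nu G+rG'\|\leq\sqrt{d\omega}\,\frac{4h_1}\mu\|W\| .
$$
For $z\in\C^d$ we have $|\operatorname{Im}\sqrt{z_1^2+\dots+z_d^2}|\leq|\operatorname{Im}z|$. So $\psi$ extends to an entire function which is $O((1+|z|)e^{a|\operatorname{Im}z|})$. By the Paley--Wiener--Schwartz theorem, $\widehat\psi$ is supported in $\{|\xi|\leq a/2\pi\}$. The divergence theorem, Parseval's identity and \eqref{eq:N} now give
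$$
d\omega\sum_km_kG(r_k)=\int_{\R^d}f\psi\dd x\leq d\omega\,N(a)\,\frac{4h_1}\mu\|W\| .
$$
On the other hand, $\sum_km_kG(r_k)\geq\frac14h_1^2\|W\|^2$ by \eqref{eq:hump}. Therefore
\begin{equation}\label{eq:W}
\|W\|\leq\frac{16N(a)}{\mu h_1}.
\end{equation}

\emph{Step 3: conclusion.} The sets $E_k$ are nested and $c\leq\nu\beta\leq1/3$. Hence
\begin{align*}
\Bigl\|\sum_{r_k>\nu}c_k\ffi_k\Bigr\|_2^2&=\omega\sum_{r_k,r_l>\nu}m_km_l\,e^{-\nu|\log(r_k/r_l)|}\\
&\leq\frac{C\omega}{\beta^2}\iint W(\rho)W(\rho')\,e^{-\nu|\log(\rho/\rho')|}\,\frac{\mathrm{d}\rho}\rho\,\frac{\mathrm{d}\rho'}{\rho'}\leq Cd\omega\|W\|^2 ,
\end{align*}
where the last step is Young's inequality again. It remains to use \eqref{eq:W} and \eqref{eq:h1}.
\end{proof}

\subsection{Proof of Theorem \ref{th:L2}}
Bounding concentration by the sharp Hausdorff--Young inequality is a known idea; see for instance \cite{BCO}. The point here is that the optimized bound is a power of Kapteyn's function, and so matches the decay of $J_\mu^2$.

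Let $\delta=\eps/4$, so that $e^{2\delta}\leq1+\eps$. After a dilation, $\Sigma^*=B(0,e^{-\delta}/2\pi)$. By \eqref{eq:N},
$$
I:=d\omega\,N(e^\delta)^2\leq\int_{(1+\eps)\Sigma^*}|\widehat f(\xi)|^2\dd\xi .
$$
Fix $k$ with $r_k\leq\nu$, and put $z=r_k/\nu$, $z'=ze^{-\delta}$ and $\sigma=s(z')$. Stirling's inequality $\Gamma(\nu+1)\geq\sqrt{2\pi\nu}\,(\nu/e)^\nu$ gives
$$
|E_k||\Sigma|\leq(ez'/2)^{2\nu}e^{-\ell}.
$$
Choose $1/p=(1+\sigma)/2$. Then
$$
p^{1/p}q^{-1/q}=\Bigl(\frac2{z'}\Bigr)^\sigma\sqrt{\frac{1-\sigma}{1+\sigma}}.
$$
H\"older's inequality and \eqref{eq:beckner} yield
$$
\|\widehat{\ffi_k}\|_{L^2(\Sigma)}\leq|E_k|^{1/2}\bigl(p^{1/p}q^{-1/q}\bigr)^\nu\bigl(|E_k||\Sigma|\bigr)^{\sigma/2}\leq\sqrt\omega\,r_k^\nu\,\Omega(z')^\nu e^{-\sigma\ell/2}.
$$
The function $u\mapsto s(ze^{-u})$ is concave and non-negative, so
$$
\log\frac{\Omega(z)}{\Omega(z')}=\int_0^\delta s(ze^{-u})\dd u\geq\frac{\delta\sigma}2 .
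$$
Moreover $\sigma\geq s(z)$ and $\sigma\geq\sqrt\delta$. By Lemma \ref{lem:bessel}(i),
$$
\Omega(z')^\nu e^{-\sigma\ell/2}\leq C(\nu\sigma+\nu^{2/3})\,e^{-\sigma(\ell+\nu\delta)/2}J_\mu(r_k/2)^2\leq CX\,J_\mu(r_k/2)^2,
$$
where
$$
X=\frac\nu{\ell+\nu\delta}+\nu^{2/3}e^{-\nu\delta^{3/2}/2}.
$$
We sum over the $k$ with $r_k\leq\nu$ using Lemma \ref{lem:small}. The other terms are handled by Plancherel's theorem and Lemma \ref{lem:large}. This gives
$$
\int_\Sigma|\widehat\ffi(\xi)|^2\dd\xi\leq C\left(\frac{\ell X^2}\nu+\frac1{\delta+\nu^{-2/3}}\right)I .
$$
Finally, $\ell\leq C\nu^{1/3}$ and $e^{-\nu\delta^{3/2}}\leq C/(1+\nu^{2/3}\delta)$, so
$$
\frac{\ell X^2}\nu\leq\frac{2\nu}{\ell+\nu\delta}+\frac C{\delta+\nu^{-2/3}},\qquad\frac1{\delta+\nu^{-2/3}}\leq\frac{C\nu}{\ell+\nu\delta}.
$$
Since $\ell+\nu\delta\geq\log(2d)+\eps d/8$, the theorem follows. \qed

\section{Nazarov's uncertainty principle and the reverse inequality}

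\subsection{A slicing argument}
The proof in \cite{Ja1} periodizes in all variables and then applies Fontes-Merz's multidimensional Tur\'an lemma \cite{FM}, which is proved by induction on the dimension. We make the induction directly on the uncertainty principle. The slices of $S$ and $\Sigma$ may have very different sizes, and we account for this by a weight. It matters that small slices cost nothing, which is the first case of the next lemma.

\begin{lemma}\label{lem:fiber}
Let $E,F\subset\R^n$ have finite measure. Assume either that $|E||F|\leq1/10$ and $\theta=1$, or that $\theta\geq2D(E,F)$. Then, for every $h\in L^2(\R^n)$,
$$
\int_F|\widehat h|^2\leq\theta\left(\frac12\int_{\R^n\setminus F}|\widehat h|^2+3\int_{\R^n\setminus E}|h|^2\right).
$$
The same holds with the roles of $(h,E)$ and $(\widehat h,F)$ exchanged.
\end{lemma}

\begin{proof}
The second case follows from the definition of $D$. In the first case, writing $h=h\chi_E+h\chi_{\R^n\setminus E}$ gives
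$$
\|\widehat h\|_{L^2(F)}\leq(|E||F|)^{1/2}\|h\|_2+\|h\|_{L^2(\R^n\setminus E)}.
$$
Thus $\int_F|\widehat h|^2\leq\frac15\|\widehat h\|_2^2+2\int_{\R^n\setminus E}|h|^2$, and we absorb $\frac15\int_F|\widehat h|^2$ in the left-hand side.
\end{proof}

Let $d\geq2$, and write $x=(x_1,x')$ and $\xi=(\xi_1,\xi')$ in $\R\times\R^{d-1}$. Given $S,\Sigma\subset\R^d$ of finite measure, consider the slices
$$
S_{x_1}=\{x':(x_1,x')\in S\}\subset\R^{d-1},\qquad\Sigma^{\xi'}=\{\xi_1:(\xi_1,\xi')\in\Sigma\}\subset\R .
$$
For $\lambda>0$ and $j\in\Z$, put
\begin{align*}
X_j&=\{x_1:|S_{x_1}|>\lambda2^j\},&a_j&=2^{j+1}|X_{j+1}|,\\
Y_j&=\{\xi':|\Sigma^{\xi'}|>2^j\},&b_j&=\lambda2^{j+1}|Y_j| .
\end{align*}
Since $\sum_{2^j<t}2^j\leq2t$, Fubini's theorem gives
\begin{equation}\label{eq:sums}
\sum_{j\in\Z}a_j\leq\frac{2|S|}\lambda,\qquad\sum_{j\in\Z}b_j\leq4\lambda|\Sigma| .
\end{equation}
In particular the set $\mathcal J=\{j:b_j>1/10\}$ is finite.

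\begin{prop}\label{prop:slice}
For $j\in\mathcal J$, let $\theta_j\geq1$ satisfy $2D(E,Y_j)\leq\theta_j$ for every $E\subset\R^{d-1}$ with $|E|\leq\lambda2^{j+1}$. Then
$$
D(S,\Sigma)\leq8\,e^{2A|S|/\lambda}\prod_{j\in\mathcal J}\theta_j .
$$
\end{prop}

\begin{proof}
Let $\ffi\in L^2(\R^d)$ and
$$
\mathcal E=\int_{\R^d\setminus S}|\ffi|^2+\int_{\R^d\setminus\Sigma}|\widehat\ffi|^2 .
$$
Let $g(x_1,\xi')$ be the Fourier transform of $\ffi$ in the variable $x'$ alone. For almost every $x_1$, the function $g(x_1,\cdot)$ is the Fourier transform of $\ffi(x_1,\cdot)$. For almost every $\xi'$, the function $\widehat\ffi(\cdot,\xi')$ is the Fourier transform of $g(\cdot,\xi')$.

\emph{Step 1: a partition.} Let $j(x_1)$ be the largest $j$ with $x_1\in X_j$, and let $k(\xi')$ be the largest $k$ with $\xi'\in Y_k$. We set them equal to $-\infty$ when the slice has measure zero, and we discard the null set of slices of infinite measure. Let
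$$
Z=\{(x_1,\xi'):j(x_1)=-\infty\text{ or }k(\xi')=-\infty\}.
$$
Plancherel's theorem on the slices gives $\int_Z|g|^2\leq\mathcal E$. For $i\in\Z$, define
\begin{align*}
P_{2i}&=\{j(x_1)=i\leq k(\xi')\},&Q_{2i}&=\{j(x_1)=i>k(\xi')\},\\
P_{2i+1}&=\{k(\xi')=i<j(x_1)\},&Q_{2i+1}&=\{k(\xi')=i\geq j(x_1)\}.
\end{align*}
The sets $P_n$ partition the complement of $Z$. The sets $Q_n$ are pairwise disjoint, and
\begin{equation}\label{eq:order}
Q_n\subset Z\cup\bigcup_{l<n}P_l .
\end{equation}

\emph{Step 2: one inequality for each piece.} Put $T_{2i}=\theta_i$ if $i\in\mathcal J$, and $T_{2i+1}=e^{Aa_i}$ if $a_i>1/10$. Put $T_n=1$ in all other cases.

If $j(x_1)=i$, then $|S_{x_1}|\leq\lambda2^{i+1}$, so $|S_{x_1}||Y_i|\leq b_i$. We may therefore apply Lemma \ref{lem:fiber} to $\ffi(x_1,\cdot)$ and the pair $(S_{x_1},Y_i)$, with $\theta=T_{2i}$.

If $k(\xi')=i$, then $|X_{i+1}||\Sigma^{\xi'}|\leq a_i$. By \eqref{eq:nazarov}, we may apply the exchanged form of the lemma to $g(\cdot,\xi')$ and the pair $(X_{i+1},\Sigma^{\xi'})$, with $\theta=T_{2i+1}$.

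Integrating over these $x_1$, respectively these $\xi'$, we obtain
\begin{equation}\label{eq:piece}
\int_{P_n}|g|^2\leq T_n\left(\frac12\int_{Q_n}|g|^2+3\mathcal E_n\right),\qquad n\in\Z .
\end{equation}
Here $\mathcal E_{2i}$ is the integral of $|\ffi|^2$ over $\{x\notin S:j(x_1)=i\}$, and $\mathcal E_{2i+1}$ is the integral of $|\widehat\ffi|^2$ over $\{\xi\notin\Sigma:k(\xi')=i\}$. Thus $\sum_n\mathcal E_n\leq\mathcal E$.

\emph{Step 3: the weight.} Only finitely many $T_n$ differ from $1$, so
$$
w_n=\prod_{l\leq n}T_l^{-1}
$$
is well defined, non-increasing in $n$, and at most $1$. Let $w$ be the function equal to $w_n$ on $P_n$ and to $1$ on $Z$. By \eqref{eq:order}, we have $w_nT_n=w_{n-1}\leq w$ on $Q_n$. Multiplying \eqref{eq:piece} by $w_n$ gives
$$
\int_{P_n}w|g|^2\leq\frac12\int_{Q_n}w|g|^2+3\mathcal E_n .
$$
We sum over $n$, use that the $Q_n$ are disjoint, and add the integral over $Z$:
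$$
\int w|g|^2\leq\frac12\int w|g|^2+4\mathcal E .
$$
All these integrals are finite, so $\int w|g|^2\leq8\mathcal E$. Since $w\geq\prod_nT_n^{-1}$, we get
$$
\|\ffi\|_2^2=\|g\|_2^2\leq8\mathcal E\prod_nT_n .
$$
By \eqref{eq:sums}, the odd indices contribute at most $e^{2A|S|/\lambda}$ to the product.
\end{proof}

\subsection{Proof of Theorem \ref{th:naz}}
If $|S||\Sigma|=0$, then $D(S,\Sigma)\leq1$, so we may assume that both measures are positive. We prove the theorem by induction on $d$, together with the following statement for $E,F\subset\R^d$:
\begin{equation}\label{eq:ind}
2D(E,F)\leq e^{400At}\qquad\text{whenever }|E||F|\leq t\text{ and }t\geq\tfrac1{10}.
\end{equation}
For $d=1$, \eqref{eq:ind} follows from \eqref{eq:nazarov}. Assume that it holds in dimension $d-1$. We may then take $\theta_j=e^{400Ab_j}$ in Proposition \ref{prop:slice}, and \eqref{eq:sums} gives
$$
D(S,\Sigma)\leq8\exp\left(\frac{2A|S|}\lambda+1600A\lambda|\Sigma|\right).
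$$
Optimizing in $\lambda$, we find
$$
D(S,\Sigma)\leq8\,e^{114A\sqrt{|S||\Sigma|}}.
$$
For $t\geq1/10$ we have $\log16+114A\sqrt t\leq(28+361A)t\leq400At$. So \eqref{eq:ind} holds in dimension $d$, and the induction is complete.

Finally, if $\ffi$ vanishes outside $S$, then
$$
\int_{\R^d\setminus\Sigma^*}\bigl|\widehat{|\ffi|^*}\bigr|^2\leq\|\ffi\|_2^2\leq D(S,\Sigma)\int_{\R^d\setminus\Sigma}|\widehat\ffi|^2,
$$
which is \eqref{eq:reverse}. \qed

\subsection{Proof of Theorem \ref{th:log}}
By the symmetry and affine invariance of $D$, it suffices to prove the following. Let $u>0$, $0<v\leq1$ and $L=1+\log(1/v)$. If $|S|\leq u$, $\Sigma\subset[0,1]^d$ and $|\Sigma|\leq v$, then
\begin{equation}\label{eq:indlog}
\log\bigl(2D(S,\Sigma)\bigr)\leq C_d\bigl(1+(uv)^{1/d}L^{\gamma_d}\bigr).
\end{equation}
For $d=1$ this is Nazarov's theorem. Let $d\geq2$, and assume \eqref{eq:indlog} in dimension $n=d-1$.

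We have $Y_j\subset[0,1]^n$, and $Y_j$ is empty for $j\geq0$. For $j<0$, put
$$
v_j=\begin{cases}\max(|Y_j|,v)&\text{if }2^j>v,\\1&\text{if }2^j\leq v.\end{cases}
$$
Then $|Y_j|\leq v_j$ and $v\leq v_j\leq1$. For $j\in\mathcal J$ we have $\lambda2^{j+1}v_j\geq b_j>1/10$, so the additive constant in the induction hypothesis can be absorbed. We may therefore take
$$
\log\theta_j=C_d(\lambda2^jv_j)^{1/n}L^{\gamma_n}.
$$
There are at most $2L$ indices with $v<2^j<1$, and the sum of $2^jv_j$ over them is at most $2|\Sigma|+v\leq3v$. Using H\"older's inequality for these indices and a geometric series for the others, we get
$$
\sum_{j<0}(2^jv_j)^{1/n}\leq C_d\,v^{1/n}L^{1-1/n}.
$$
As $n\gamma_n+n-1=d\gamma_d$, Proposition \ref{prop:slice} gives
$$
\log\bigl(2D(S,\Sigma)\bigr)\leq C_d\Bigl(1+\frac u\lambda+\bigl(\lambda vL^{d\gamma_d}\bigr)^{1/n}\Bigr).
$$
Choose $\lambda$ so that $u/\lambda=(uv)^{1/d}L^{\gamma_d}$. The last two terms are then equal, and \eqref{eq:indlog} follows. \qed

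\subsection{The unrestricted reverse inequality is false}

\begin{prop}
For every $\Sigma\subset\R^d$ of finite positive measure, there is $\ffi\in L^2(\R^d)$ for which \eqref{eq:reverse} fails with every finite $\kappa$.
\end{prop}

\begin{proof}
Take $\widehat\ffi=\chi_\Sigma$, so that the right-hand side of \eqref{eq:reverse} is zero, and let $f=|\ffi|^*$. Then $\|f\|_\infty=\|f\|_2^2=|\Sigma|$. Suppose that $\widehat f$ vanishes outside $\Sigma^*$. Then $f$ is continuous and radially non-increasing, so
$$
|\Sigma|=f(0)=\int_{\Sigma^*}\widehat f\leq|\Sigma|^{1/2}\|f\|_2=|\Sigma| .
$$
Equality in Cauchy--Schwarz forces $\widehat f=\chi_{\Sigma^*}$. This is impossible, because the inverse Fourier transform of $\chi_{\Sigma^*}$ takes negative values.
\end{proof}

\section{An application to the free Schr\"odinger equation}

Let $v$ solve $i\partial_tv+\frac1{4\pi}\Delta v=0$ with $v(\cdot,0)=v_0\in L^2(\R^d)$. For $t>0$ we have $|v(x,t)|=t^{-d/2}|\widehat{\ffi}(x/t)|$, where $\ffi(y)=e^{i\pi|y|^2/t}v_0(y)$. Since $|\ffi|=|v_0|$, Theorems \ref{th:L2} and \ref{th:naz} applied to $\ffi$ and $t^{-1}\Sigma$ give the following.

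\begin{coro}
Let $t>0$, $0\leq\eps\leq1$, and let $S,\Sigma\subset\R^d$ have finite positive measure. Then
$$
\int_\Sigma|v(x,t)|^2\dd x\leq\frac{Cd}{\log(2d)+\eps d}\int_{\frac{1+\eps}t\Sigma^*}\bigl|\widehat{|v_0|^*}(\xi)\bigr|^2\dd\xi
$$
and, if $d\geq2$,
$$
\|v_0\|_2^2\leq8\,e^{C\sqrt{|S||\Sigma|/t^d}}\left(\int_{\R^d\setminus S}|v_0(x)|^2\dd x+\int_{\R^d\setminus\Sigma}|v(x,t)|^2\dd x\right).
$$
\end{coro}

The first estimate sharpens the corresponding one in \cite{Ja2}. The second is a two-time observability inequality, obtained from the uncertainty principle as in \cite{WWZ}.

\section{Concluding remarks}

Two natural statements remain unproved. The first is that the best constant in \eqref{eq:jaming} is bounded independently of $d$. Theorem \ref{th:L2} gives this only after a dilation of the ball, and we do not claim that $d/\log d$ is the true order.

The second is \eqref{eq:conj} for arbitrary sets when $d\geq3$. In that case Proposition \ref{prop:slice} leads to the sum $\sum_{j\in\mathcal J}b_j^{1/(d-1)}$, while the measure of $\Sigma$ controls only $\sum_jb_j$. This loses nothing when $d=2$. In higher dimensions it loses a power of the number of dyadic sizes among the slices, which is the source of the logarithm in Theorem \ref{th:log}.

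\begin{thebibliography}{99}

\bibitem{AS} L. D. Abreu and M. Speckbacher, \emph{Optimal concentration in the Paley--Wiener space}, arXiv:2607.19192 (2026).

\bibitem{AB} W. O. Amrein and A. M. Berthier, \emph{On support properties of $L^p$-functions and their Fourier transforms}, J. Funct. Anal. 24 (1977), 258--267.

\bibitem{Bk} W. Beckner, \emph{Inequalities in Fourier analysis}, Ann. of Math. 102 (1975), 159--182.

\bibitem{Be} M. Benedicks, \emph{On Fourier transforms of functions supported on sets of finite Lebesgue measure}, J. Math. Anal. Appl. 106 (1985), 180--183.

\bibitem{BCO} P. Boggiatto, E. Carypis and A. Oliaro, \emph{Two aspects of the Donoho--Stark uncertainty principle}, J. Math. Anal. Appl. 434 (2016), 1489--1503.

\bibitem{DS} D. L. Donoho and P. B. Stark, \emph{A note on rearrangements, spectral concentration, and the zero-order prolate spheroidal wavefunction}, IEEE Trans. Inform. Theory 39 (1993), 257--260.

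\bibitem{FM} N. Fontes-Merz, \emph{A multidimensional version of Tur\'an's lemma}, J. Approx. Theory 140 (2006), 27--30.

\bibitem{GY} W. Gan and Y. Yang, \emph{Uncertainty principle on $\mathbb T^m\times\R^n$}, arXiv:2611.11361 (2026).

\bibitem{Ga} G. Gasper, \emph{Positive integrals of Bessel functions}, SIAM J. Math. Anal. 6 (1975), 868--881.

\bibitem{Ja1} Ph. Jaming, \emph{Nazarov's uncertainty principles in higher dimension}, J. Approx. Theory 149 (2007), 30--41.

\bibitem{Ja2} Ph. Jaming, \emph{On the Fourier transform of the symmetric decreasing rearrangements}, Ann. Inst. Fourier 61 (2011), 53--77; arXiv:0809.0604.

\bibitem{LL} E. H. Lieb and M. Loss, \emph{Analysis}, 2nd ed., Amer. Math. Soc., 2001.

\bibitem{Mo} H. L. Montgomery, \emph{A note on rearrangements of Fourier coefficients}, Ann. Inst. Fourier 26 (1976), 29--34.

\bibitem{Na} F. L. Nazarov, \emph{Local estimates for exponential polynomials and their applications to inequalities of the uncertainty principle type}, St. Petersburg Math. J. 5 (1994), 663--717.

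\bibitem{Ol} F. W. J. Olver, \emph{Asymptotics and Special Functions}, Academic Press, 1974.

\bibitem{WWZ} G. Wang, M. Wang and Y. Zhang, \emph{Observability and unique continuation inequalities for the Schr\"odinger equation}, J. Eur. Math. Soc. 21 (2019), 3513--3572.

\bibitem{Wa} G. N. Watson, \emph{A Treatise on the Theory of Bessel Functions}, 2nd ed., Cambridge Univ. Press, 1944.

\end{thebibliography}

\end{document}
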